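\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QC}{\mathrm{QC}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\title{The Kuranishi space is a derived invariant}
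\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that derived-equivalent smooth projective varieties over a field of characteristic $0$ have equivalent classical deformation functors. Over $\bC$, their Kuranishi spaces are therefore isomorphic. No cohomological vanishing is assumed, so the given equivalence may carry commutative deformations to noncommutative ones. We correct it by an automorphism of the noncommutative deformation problem. As applications, we show that $h^1(\rT_X)$, unobstructedness, the scheme of Poisson structures and the infinitesimal Torelli property are derived invariants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over a field $k$ of characteristic $0$. Every deformation of $X$ gives a deformation of the $k$-linear $\infty$-category $\QC(X)$. Moore \cite{Moo} studies the resulting period map
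\[\theta\colon \Def_X\longrightarrow \mathrm{CatDef}_{\QC(X)}\]
and computes its derivative. On tangent spaces it is the inclusion of the middle term of the Hochschild--Kostant--Rosenberg (HKR) decomposition
\begin{equation}\label{hkr2}
\HH^2(X)\cong \rH^2(X,\cO_X)\oplus \rH^1(X,\rT_X)\oplus \rH^0(X,\Lambda^2\rT_X).
\end{equation}
The target of $\theta$ depends only on $\QC(X)$, and one would like to know how far the same is true of its source.

The difficulty is that a derived equivalence need not respect \eqref{hkr2}; see \cite{Tod09}, \cite{BBP}. For example, if $A$ is an abelian variety, the Fourier transform on $A\times\mathbf P^1$ sends the commutative directions $\rH^1(\cO_A)\otimes\rH^0(\rT_{\mathbf P^1})$ to bivector fields. So the equivalence does not in general induce any map between the commutative deformation spaces. Existing comparison theorems avoid this by assuming that one or both outer terms of \eqref{hkr2} vanish.

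In this paper we show that the two deformation spaces are nevertheless always isomorphic.

\subsection{Statement of results}
Write $\Def_X(B)$ for the groupoid of flat deformations of $X$ over a (discrete) Artinian local $k$-algebra $B$ with residue field $k$. Our main result is the following.

\begin{mainthm}\label{thmA}
Let $X$ and $Y$ be derived-equivalent smooth projective varieties over a field $k$ of characteristic $0$. There are equivalences of groupoids
\[\Def_X(B)\simeq\Def_Y(B),\]
natural in $B$. If $k=\bC$, the Kuranishi spaces of $X$ and $Y$ are isomorphic as (possibly nonreduced) germs of complex analytic spaces.
\end{mainthm}

\begin{remark}
The hypothesis on the characteristic cannot be dropped: the derived-equivalent Calabi--Yau threefolds of Addington--Bragg \cite{AB} in characteristic $3$ have different $h^1(\rT)$. Note also that deformation spaces can be arbitrarily singular \cite{Vak}, so Theorem \ref{thmA} is much more than a statement about tangent spaces.
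\end{remark}

We deduce Theorem \ref{thmA} from a statement about differential graded Lie algebras (DGLA). Let
\[\fp_X=\mathrm R\Gamma\Big(X,\bigoplus_{p\ge0}\Lambda^p\rT_X[1-p]\Big)\]
be the DGLA of polyvector fields. Its cohomology in degree $m-1$ is
\[\HT^m(X)=\bigoplus_p \rH^{m-p}(X,\Lambda^p\rT_X).\]
We give $\Lambda^p\rT_X$ the \emph{weight} $1-p$. The Schouten bracket adds weights, and the part of weight $0$ is the Kodaira--Spencer algebra $\mathrm R\Gamma(X,\rT_X)$.

\begin{mainthm}\label{thmB}
Let $X$ and $Y$ be as in Theorem \ref{thmA}. There is a minimal $L_\infty$-algebra $H$ with two commuting weight gradings $\lambda$ and $\mu$, each respected by all the brackets, such that:
\begin{enumerate}
\item $(H,\lambda)$ is a weight-graded minimal model of $\fp_X$, and $(H,\mu)$ is a weight-graded minimal model of $\fp_Y$;
\item $\lambda$ and $\mu$ coincide on $H^i$ for $i\le1$.
\end{enumerate}
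In particular, there is an isomorphism $\HT^{\bullet+1}(X)\cong\HT^{\bullet+1}(Y)$ of graded Lie algebras which respects the HKR decompositions of $\HT^1$ and $\HT^2$.
\end{mainthm}

The geometric input is that twisting by an ample line bundle puts the two HKR decompositions in general position. For $\xi\in\HT^m(X)$, let $\xi^{(p)}$ be its component in $\rH^{m-p}(X,\Lambda^p\rT_X)$. For an equivalence $\Phi$, let $\Phi_*$ be the induced isomorphism on $\HT^\bullet$ (Notation \ref{push}).

\begin{mainthm}\label{thmC}
Let $\Phi\colon\QC(X)\to\QC(Y)$ be an equivalence, with $X,Y$ as in Theorem \ref{thmA}. Let $M$ be an ample line bundle on $Y$, and put $\Phi_s=M^{\otimes s}\otimes\Phi(-)$. For all but finitely many $s\in\mathbf Z$, the following maps are isomorphisms:
\begin{enumerate}
\item $\rH^q(X,\cO_X)\to\rH^q(Y,\cO_Y)$, $\ \alpha\mapsto(\Phi_{s*}\alpha)^{(0)}$, for $q=1,2$;
\item $\rH^0(Y,\Lambda^2\rT_Y)\to\rH^0(X,\Lambda^2\rT_X)$, $\ \pi\mapsto(\Phi_{s*}^{-1}\pi)^{(2)}$.
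\end{enumerate}
\end{mainthm}

Part (1) is due to Abuaf \cite{Abu26}; our contribution is part (2). Finally, we record some consequences.

\begin{corollary}\label{cor}
Let $X$ and $Y$ be derived-equivalent smooth projective complex varieties.
\begin{enumerate}
\item We have $h^1(\rT_X)=h^1(\rT_Y)$, and $X$ and $Y$ have the same number of moduli. Moreover, $X$ is unobstructed if and only if $Y$ is.
\item There is a linear isomorphism $\rH^0(X,\Lambda^2\rT_X)\cong\rH^0(Y,\Lambda^2\rT_Y)$ identifying the closed subschemes of Poisson structures.
\item The maps $\rH^1(X,\rT_X)\to\End\rH^*(X,\bC)$ and $\rH^1(Y,\rT_Y)\to\End\rH^*(Y,\bC)$ have kernels of the same dimension. Thus the infinitesimal Torelli theorem for total cohomology holds for $X$ if and only if it holds for $Y$.
\end{enumerate}
\end{corollary}

\subsection{Relation to other work}
Moore \cite[\S1.1]{Moo} proves that derived-equivalent smooth proper schemes have isomorphic classical deformation functors if $\rH^1(\cO)$, $\rH^2(\cO)$ and $\rH^0(\Lambda^2\rT)$ vanish on both. He reports that Kurama--Perry obtained this independently. The case of strict Calabi--Yau varieties of dimension at least three in characteristic $0$ is due to Morimura \cite{Mor}. More recently, Kurama \cite{Kur} has used deformations of gerbes to compare deformation functors of partners with $\rH^0(\Lambda^2\rT)=0$. In these works the isomorphism is induced by the equivalence. Theorem \ref{thmA} removes every vanishing hypothesis for projective varieties in characteristic $0$. The theorem of \cite{Moo} also holds in mixed characteristic, where it bears on Lieblich's question about liftability. We prove nothing in that setting.

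Popa--Schnell \cite{PS} showed that $h^0(\rT)$ and $h^1(\cO)$ are derived invariants, and Abuaf \cite[Theorem 1]{Abu26} did the same for $h^2(\cO)$. Abuaf's theorem implies Theorem \ref{thmC}(1). We give a short proof for completeness, and it rests on his method of comparing an operator with its complex conjugate through the Hodge--Riemann relations. To our knowledge, even the invariance of the numbers $h^1(\rT)$ and $h^0(\Lambda^2\rT)$ is new.

Two further ideas have clear precedents. The study of the canonical class along the support of a kernel goes back to Kawamata \cite{Kaw} and Toda \cite{Tod06}; we combine it with Campana's quotient theorem \cite{Cam}. Taelman \cite{Tae} uses a derived-invariant Lie algebra to repair the failure of an equivalence to respect the grading on the cohomology of a hyperk\"ahler variety. Our use of an algebraic group is in the same spirit.

\subsection{Outline of proof}
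By Kontsevich's formality theorem, $\fp_X$ and $\fp_Y$ are both models of one Hochschild DGLA. Their common minimal model $H$ thus carries two actions of $\Gm$, whose fixed parts control $\Def_X$ and $\Def_Y$. Tensoring with ample line bundles on $X$ and on $Y$ gives further automorphisms of $H$. Let $G$ be the algebraic group generated by the linear parts of all of these. Theorem \ref{thmC}, applied in both directions, and the Bruhat decomposition give an element of $G$ conjugating one action to the other on $\HT^{\le2}$. We lift it to an $L_\infty$-automorphism and arrange that the two actions commute. The part of $H$ fixed by both then controls $\Def_X$ as well as $\Def_Y$. In particular, we never have to compare the obstruction spaces $\rH^2(\rT_X)$ and $\rH^2(\rT_Y)$.

Theorem \ref{thmC}(2) cannot be read off from the Hodge theory of $X$ and $Y$, since a bivector field may act by zero on cohomology. We show instead that $\Phi$ is generically a family of equivalences between varieties with $c_1=0$. Schouten brackets with functions on the base detect the parts of a bivector transverse to the fibres. The remaining part is parallel for a Ricci-flat metric, and so is visible in the cohomology of a fibre.

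\subsection{Organisation}
Section \ref{poly} collects the facts we need about the action of equivalences on polyvector fields. Section \ref{fibres} constructs the fibration, and Section \ref{position} proves Theorem \ref{thmC}. We prove Theorem \ref{thmB} in Section \ref{conj}, and deduce Theorem \ref{thmA} and Corollary \ref{cor} in the last section.

\subsection{Notation and conventions}
The field $k$ has characteristic $0$, varieties are geometrically integral and quasiprojective, and all functors are derived. We use cohomological indexing. An \emph{equivalence} $\QC(X)\to\QC(Y)$ means a $k$-linear equivalence of $\infty$-categories. Colimit-preserving $k$-linear functors $\QC(X)\to\QC(Y)$ correspond to kernels in $\QC(X\times Y)$ \cite[Theorem 8.9]{Toe}. By Orlov's theorem \cite[Theorem 5.14]{Huy}, smooth projective varieties admit such an equivalence if and only if $\mathrm D^b(X)\simeq\mathrm D^b(Y)$ as $k$-linear triangulated categories; they then have the same dimension. We identify gradings with actions of $\Gm$, and write $W_{\lambda\ge i}$ for the sum of the weight spaces of $\lambda$ in $W$ of weight at least $i$.

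\section{Polyvector fields and derived equivalences}\label{poly}

\subsection{Formality}
Let $X$ be a smooth variety. We compute $\fp_X$ by the Thom--Sullivan construction for a finite affine cover, so that it is a weight-graded DGLA. Let
\[\HH^\bullet(X)=\Ext^\bullet_{X\times X}(\Delta_*\cO_X,\Delta_*\cO_X)\]
be the graded endomorphism algebra of the identity functor of $\QC(X)$. We identify it in the usual way with the cohomology of the Hochschild complex of $\mathrm{Perf}(X)$. Let
\[I_X\colon\HT^\bullet(X)\xrightarrow{\ \cong\ }\HH^\bullet(X)\]
be contraction with $\mathrm{td}_X^{1/2}$ followed by the HKR isomorphism.

\begin{notation}\label{push}
An equivalence $\Phi\colon\QC(X)\to\QC(Y)$ between smooth varieties induces an isomorphism $\HH^\bullet(X)\to\HH^\bullet(Y)$. We write $\Phi_*\colon\HT^\bullet(X)\to\HT^\bullet(Y)$ for the corresponding map under $I_X$ and $I_Y$.
\end{notation}

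\begin{theorem}[Kontsevich, Calaque--Van den Bergh, Keller]\label{formality}
The map $\Phi_*$ is induced by an isomorphism $\fp_X\simeq\fp_Y$ in the homotopy category of DGLA. In particular, it preserves Schouten brackets.
\end{theorem}

\begin{proof}
This is a combination of published results. Calaque--Van den Bergh \cite[\S1]{CV}, globalising \cite{Kon}, show that the Todd-twisted HKR map from polyvector fields to polydifferential operators comes from an isomorphism in the homotopy category of sheaves of DGLA. The derived global sections of the sheaf of polydifferential operators form the Hochschild DGLA of $\mathrm{Perf}(X)$, by \cite[Theorem 3.1]{VdB} and \cite[\S\S6--7]{LV}. Finally, the isomorphism on Hochschild cohomology induced by an equivalence lifts to Hochschild complexes in the homotopy category of $B_\infty$-algebras, hence of DGLA \cite[\S5.4]{Kel}.
\end{proof}

\subsection{The action on singular cohomology}
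Suppose that $k=\bC$ and that $X$ is smooth and projective. A class $\xi\in\HT^m(X)$ acts by contraction on $\rH^*(X,\bC)=\bigoplus\rH^b(X,\Omega^a_X)$, and we denote this operator by $\iota_\xi$. The operator $\iota_{\xi^{(p)}}$ has Hodge bidegree $(-p,m-p)$, and so total degree $m-2p$. For $p=0$ it is the cup product. Given an operator $x$ on $\rH^*(X,\bC)$, we put $\bar x(v)=\overline{x(\bar v)}$.

\begin{theorem}[Calaque--Rossi--Van den Bergh, Macr\`i--Stellari]\label{action}
Let $\Phi$ be an equivalence between smooth projective complex varieties $X$ and $Y$, and let $\Phi^{\rH}\colon\rH^*(X,\mathbf Q)\to\rH^*(Y,\mathbf Q)$ be the isomorphism defined by the Mukai vector of its kernel. Then
\[\iota_{\Phi_*\xi}=\Phi^{\rH}\circ\iota_\xi\circ(\Phi^{\rH})^{-1}\qquad\text{for all }\xi\in\HT^\bullet(X).\]
\end{theorem}

This follows from \cite[Theorem 1.4]{CRV} and \cite[Theorem 1.2]{MS}; see \cite[\S2.2]{Tae}. Being rational, $\Phi^{\rH}$ also intertwines the conjugate operators. If $\Phi=M\otimes-$, then $\Phi^{\rH}$ is multiplication by $e^{c_1(M)}$.

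\subsection{Restricting equivalences}
Let $i\colon F\to X$ and $j\colon F'\to Y$ be morphisms of smooth varieties.

\begin{definition}
We say that an equivalence $\Phi\colon\QC(X)\to\QC(Y)$ \emph{restricts to} an equivalence $\Psi\colon\QC(F)\to\QC(F')$ if $\Psi i^*\simeq j^*\Phi$. We call classes $\xi\in\HT^\bullet(X)$ and $\zeta\in\HT^\bullet(F)$ \emph{related} if they have the same image under the natural maps
\begin{equation}\label{cospan}
\HT^\bullet(X)\longrightarrow\bigoplus_p\rH^{\bullet-p}(F,\Lambda^pi^*\rT_X)\longleftarrow\HT^\bullet(F).
\end{equation}
\end{definition}

\begin{lemma}\label{related}
Suppose that $\Phi$ restricts to $\Psi$, and that $i^*\mathrm{td}_X=\mathrm{td}_F$ and $j^*\mathrm{td}_Y=\mathrm{td}_{F'}$ in Hodge cohomology. Then $\xi$ and $\zeta$ are related if and only if $\Phi_*\xi$ and $\Psi_*\zeta$ are.
\end{lemma}

The condition on Todd classes holds for open immersions, and for closed immersions with trivial normal bundle.

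\begin{proof}
The functor $i^*$ has kernel $\Gamma_*\cO_F$, where $\Gamma=(i,\mathrm{id})\colon F\to X\times F$. Put $\underline{\HH}_X=\Delta^*\Delta_*\cO_X$. Base change gives $\Gamma^*\Gamma_*\cO_F\simeq i^*\underline{\HH}_X$, so the graded endomorphisms of $i^*$ are
\[N(i)=\Ext^\bullet_F(i^*\underline{\HH}_X,\cO_F).\]
Composing endomorphisms of the identity functors with $i^*$ gives maps
\[\HH^\bullet(X)\to N(i)\leftarrow\HH^\bullet(F).\]
The first is pullback along $i$. The second is composition with the natural map $i^*\underline{\HH}_X\to\underline{\HH}_F$.

The HKR decomposition $\underline{\HH}_X\simeq\bigoplus\Omega^p_X[p]$ is natural in $X$, since it is given on Hochschild chains by $a_0\otimes\dots\otimes a_p\mapsto a_0\,da_1\cdots da_p/p!$. It therefore identifies these two maps with \eqref{cospan}. Contraction with $\mathrm{td}_X^{1/2}$ is an automorphism of the first two terms of \eqref{cospan}, and by hypothesis it is compatible with contraction with $\mathrm{td}_F^{1/2}$ on the third. Hence $\xi$ and $\zeta$ are related exactly when $I_X\xi$ and $I_F\zeta$ give the same endomorphism of $i^*$. This condition is preserved by the identification $\Psi i^*\simeq j^*\Phi$.
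\end{proof}

\section{The Calabi--Yau fibres of an equivalence}\label{fibres}

In this section $k=\bC$. We use the following result \cite[Theorem 1.1]{Cam}; see also \cite[Theorem IV.4.16]{Kol}.

\begin{theorem}[Campana]\label{campana}
Let $X$ be a smooth projective variety. Let $T$ be a closed subset of finite type of its Chow variety, such that the general member of each irreducible component of $T$ is irreducible, and such that the members of $T$ cover $X$. Call two points equivalent if they are joined by a connected chain of members of $T$. Then there are a dense open subset $X^\circ\subset X$ and a proper surjective morphism $X^\circ\to S$ with connected fibres, whose very general fibre is an equivalence class.
\end{theorem}

\begin{proposition}\label{fibration}
Let $\Phi\colon\QC(X)\to\QC(Y)$ be an equivalence between smooth projective complex varieties. There are dense open subsets $X^\circ\subset X$ and $Y^\circ\subset Y$, a smooth affine variety $S$, and smooth projective morphisms $f\colon X^\circ\to S$ and $g\colon Y^\circ\to S$ with connected fibres, such that:
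\begin{enumerate}
\item $c_1(Y_z)=0$ in $\rH^2(Y_z,\mathbf R)$ for every closed point $z\in S$;
\item $\Phi$ restricts to an equivalence $\Phi^\circ\colon\QC(X^\circ)\to\QC(Y^\circ)$, and $\Phi^\circ_*(f^*\varphi)=g^*\varphi$ for all $\varphi\in\cO(S)$;
\item $\Phi^\circ$ restricts to an equivalence $\Phi^z\colon\QC(X_z)\to\QC(Y_z)$ for every closed point $z\in S$.
\end{enumerate}
\end{proposition}

Either $S$ or the fibres may have dimension $0$.

\begin{proof}
Let $Z\subset X\times Y$ be the support of the kernel of $\Phi$. It is also the support of the kernel of $\Phi^{-1}$. We use two standard facts \cite[Lemmas 6.4 and 6.11, Corollary 6.10]{Huy}:
\begin{itemize}
\item[(a)] both projections of $Z$ are surjective with connected fibres;
\item[(b)] for any map from a smooth projective curve to $Z$, the pullbacks of $K_X$ and $K_Y$ have the same degree.
\end{itemize}

\emph{Construction of $f$.} The irreducible components of the fibres $Z_y\subset X$, for $y\in Y$, have bounded degree. Let $T$ be the closure of the set of these components in the Chow variety. Since $Y$ is proper, each member of $T$ is contained in some $Z_y$. By (a), $T$ covers $X$, and it generates the smallest equivalence relation for which each $Z_y$ lies in a single class. Let $f\colon X^\circ\to S$ be given by Theorem \ref{campana}.

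Consider the points $z\in S$ such that some $Z_y$ meets both $X_z$ and its complement. They form a constructible set which misses the very general point. After shrinking $S$, we may therefore assume that every fibre of $f$ is a union of equivalence classes.

\emph{Construction of $g$.} Each $Z_y$ is now either disjoint from $X^\circ$ or contained in one fibre of $f$. Let $Y^\circ$ be the set of $y$ of the second kind. It is nonempty, and it is open because its complement is the image of $Z\cap((X\setminus X^\circ)\times Y)$. We have
\begin{equation}\label{saturated}
Z^\circ:=Z\cap(X^\circ\times Y)=Z\cap(X\times Y^\circ).
\end{equation}
The image of $Z^\circ$ in $S\times Y^\circ$ is proper and bijective over the smooth variety $Y^\circ$. By Zariski's main theorem, it is the graph of a morphism $g\colon Y^\circ\to S$. The map $Z^\circ\to S$ is proper with connected fibres and $Z^\circ\to Y^\circ$ is surjective, so $g$ is proper with connected fibres. We shrink $S$ so that it is smooth and affine and $f,g$ are smooth.

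\emph{Proof of (1).} By Ehresmann's theorem we may take $z$ very general. Fix $y_0\in Y_z$. Let $C_r$ be the projective scheme of chains $(x_1,y_1,\dots,x_r,y_r)$ with $(x_l,y_{l-1})$ and $(x_l,y_l)$ in $Z$ for all $l$. As $X_z$ is one equivalence class, the closed sets $y_r(C_r)$ have union $Y_z$. Since $Y_z$ is irreducible and $\bC$ is uncountable, $y_r\colon C_r\to Y_z$ is surjective for some $r$.

Any irreducible curve in $Y_z$ is thus dominated by a smooth projective curve mapping to $C_r$. On this curve, (b) gives
\[\deg y_r^*K_Y=\deg x_r^*K_X=\deg y_{r-1}^*K_Y=\dots=\deg y_0^*K_Y=0.\]
So $K_{Y_z}=K_Y|_{Y_z}$ is numerically trivial, which proves (1).

\emph{Proof of (2).} By \eqref{saturated}, $\Phi$ sends objects vanishing on $X^\circ$ to objects vanishing on $Y^\circ$, and $\Phi^{-1}$ does the reverse. Passing to the quotients by these subcategories gives $\Phi^\circ$. It induces an automorphism $\varphi\mapsto\varphi'$ of
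\[\cO(S)=\HH^0(X^\circ)=\HH^0(Y^\circ).\]
Let $x\in X_z$ be a closed point. Since $\varphi$ acts on $\cO_x$ by the scalar $\varphi(z)$, the function $\varphi'$ acts on $\Phi^\circ(\cO_x)$ by this same scalar. But $\Phi^\circ(\cO_x)$ is a nonzero coherent complex supported on $Y_z$, so $\varphi'-\varphi'(z)$ acts nilpotently on its cohomology sheaves. Hence $\varphi'(z)=\varphi(z)$ for all $z$.

\emph{Proof of (3).} Put $R=\cO(S)$. Giving an $R$-linear structure on a presentable $\bC$-linear $\infty$-category is the same as giving a map of $\mathbf E_2$-algebras over $\bC$ from $R$ to its Hochschild cochains \cite[\S5.3]{DAGX}. As $R$ is connective, such a map factors uniquely through the connective cover. For $\QC(Y^\circ)$ this cover is the discrete ring $\HH^0(Y^\circ)$, because $\HH^{<0}(Y^\circ)=0$. An $R$-linear structure on $\QC(Y^\circ)$ is therefore determined by a ring map $R\to\HH^0(Y^\circ)$.

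By (2), it follows that $\Phi^\circ$ refines to an $R$-linear equivalence. Now base change along $R\to\bC$ at the point $z$, using $\QC(X^\circ)\otimes_R\bC\simeq\QC(X_z)$ and the same formula for $Y^\circ$ \cite[Theorem 4.7]{BFN}.
\end{proof}

\section{General position of HKR decompositions}\label{position}

We now prove Theorem \ref{thmC}. The varieties, the kernel and the line bundle $M$ are defined over a finitely generated subfield of $k$, which embeds in $\bC$. The maps in the theorem commute with field extension. So we assume throughout this section that $k=\bC$.

It is enough to prove that the maps are injective for all but finitely many $s$. Indeed, the same assertion for $\Phi^{-1}$ and an ample line bundle on $X$ then shows that source and target have equal dimension.

\subsection{Classes from the structure sheaf}
The following argument is a variant of that in \cite[\S2]{Abu26}.

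\begin{proof}[Proof of Theorem \ref{thmC}(1)]
Let $n=\dim Y$; we may assume $q\le n$. Put $\omega=c_1(M)$, and let $\ell$ be multiplication by $\omega$ on $\rH^*(Y,\bC)$. The Leibniz rule gives $[\iota_\xi,\ell]=\iota_{c\xi}$, where
\[c\colon\rH^b(\Lambda^p\rT_Y)\to\rH^{b+1}(\Lambda^{p-1}\rT_Y)\]
is contraction with $\omega$, with the appropriate sign. Hence $e^{-s\ell}\iota_\xi e^{s\ell}=\iota_{e^{sc}\xi}$.

Let $U=\Phi_*\rH^q(X,\cO_X)$. For real $s$, define
\[b(s)\colon U\to\rH^q(Y,\cO_Y),\qquad b(s)\xi=(e^{sc}\xi)^{(0)}=\sum_p\frac{s^p}{p!}\,c^p\xi^{(p)}.\]
By Theorem \ref{action}, evaluated on the class $1$, the map in Theorem \ref{thmC}(1) is $b(-s)\Phi_*$. We must show that $b(s)$ is injective for all but finitely many $s$.

\emph{Step 1: a symmetry.} For $p>0$, contraction with a class in $\rH^b(\Lambda^p\rT_Y)$ kills $1$, and its image has no component of type $(n,n)$. Therefore
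\begin{equation}\label{two}
\iota_\xi(e^{s\omega})=b(s)\xi\cdot e^{s\omega},\qquad \int_Ye^{-s\omega}\,\iota_\xi v=\int_Ye^{-s\omega}\,b(s)\xi\cdot v
\end{equation}
for all $v\in\rH^*(Y,\bC)$. For $\xi,\eta\in U$, the operators $\iota_\xi$ and $\overline{\iota_\eta}$ correspond under $\Phi^{\rH}$ to cup products with classes of degree $q$. So $\iota_\xi\overline{\iota_\eta}=(-1)^q\,\overline{\iota_\eta}\iota_\xi$, and this operator is nilpotent.

Apply both sides to $e^{t\omega}$, multiply by $e^{-s\omega}$ and integrate. Using \eqref{two} and its conjugate, and cancelling the factor $(t-s)^{n-q}/(n-q)!$, we obtain
\begin{equation}\label{symmetry}
\langle b(s)\xi,b(t)\eta\rangle=\langle b(t)\xi,b(s)\eta\rangle\qquad(s,t\in\mathbf R).
\end{equation}
Here $\langle\beta,\gamma\rangle$ is $\int_Y\beta\bar\gamma\omega^{n-q}$, multiplied by the constant which makes it positive definite on $\rH^q(Y,\cO_Y)$.

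\emph{Step 2: the generic kernel is constant.} The rank of the polynomial family $b(s)$ is maximal away from finitely many $s$. Work on an interval where it is maximal, and let $\xi(s)$ be a smooth section of $\ker b(s)$. Then $b'\xi=-b\xi'$. Differentiating \eqref{symmetry} in $t$ at $t=s$ gives $\langle bu,b'v\rangle=\langle b'u,bv\rangle$ for all $u,v\in U$. Hence
\[\|b\xi'\|^2=-\langle b\xi',b'\xi\rangle=-\langle b'\xi',b\xi\rangle=0.\]
So $\ker b(s)$ is preserved by differentiation, and is constant on the interval. Any $\xi$ in it satisfies $b(s)\xi=0$ identically, which means that $c^p\xi^{(p)}=0$ for every $p$.

\emph{Step 3: the generic kernel vanishes.} Let $\xi$ be as at the end of Step 2, and put $x=\iota_\xi$. It suffices to show that $x=0$, since $\rH^q(X,\cO_X)$ acts faithfully on $\rH^*(X,\bC)$.

We have $\xi^{(0)}=0$. The operator $\iota_{\xi^{(q)}}$ has degree $-q$ and is killed by $(\operatorname{ad}\ell)^q$. But $(\operatorname{ad}\ell)^q$ is injective on operators of degree $-q$, because $\End\rH^*(Y,\bC)$ is a representation of the Lefschetz $\mathfrak{sl}_2$. So $\iota_{\xi^{(q)}}=0$, which settles the case $q=1$.

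If $q=2$, we are left with $x=\iota_{\xi^{(1)}}$. This is a derivation of bidegree $(-1,1)$ commuting with $\ell$. So $x$ and $\bar x$ preserve each primitive subspace $P^m\subset\rH^m(Y,\bC)$. The Hodge--Riemann inner product on $P^m$ is
\[h(u,v)=\pm\int_YCu\cdot\bar v\cdot\omega^{n-m},\]
where $C$ is the Weil operator. We have $Cx=-xC$, $x\omega=0$ and $\int_Y\circ\,x=0$, so that $h(xu,v)=h(u,\bar xv)$. Thus $x\bar x$ is self-adjoint on $P^m$. It is also nilpotent by Step 1, so it vanishes. Therefore $x=0$ on every $P^m$, and hence everywhere.
\end{proof}

\subsection{Polyvector fields when $c_1=0$}

\begin{proposition}\label{flat}
Let $\Psi\colon\QC(F)\to\QC(F')$ be an equivalence between smooth projective complex varieties, with $c_1(F')=0$ in $\rH^2(F',\mathbf R)$. Let $\Psi_s$ be its twist by the $s$th power of an ample line bundle on $F'$. For $p=1,2$ and all but finitely many $s$, the map
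\[\rH^0(F',\Lambda^p\rT_{F'})\to\rH^0(F,\Lambda^p\rT_F),\qquad\pi\mapsto(\Psi_{s*}^{-1}\pi)^{(p)}\]
is injective.
\end{proposition}

\begin{proof}
Take any $s$ for which Theorem \ref{thmC}(1) holds for $\Psi$. For $\xi,\eta\in\HT^p$, the operator $\iota_{\xi^{(a)}}\overline{\iota_{\eta^{(b)}}}$ has total degree $2(p-a-b)$. Its trace therefore vanishes unless $a+b=p$.

Suppose that $\xi=\Psi_{s*}^{-1}\pi$ has $\xi^{(p)}=0$. For every $\alpha\in\rH^p(F,\cO_F)$, this observation and Theorem \ref{action} give
\[0=\tr(\iota_\xi\,\overline{\iota_\alpha})=\tr(\iota_\pi\,\overline{\iota_{\Psi_{s*}\alpha}})=\tr\big(\iota_\pi\,\overline{\iota_{(\Psi_{s*}\alpha)^{(0)}}}\big).\]
The classes $(\Psi_{s*}\alpha)^{(0)}$ exhaust $\rH^p(F',\cO_{F'})$. Thus $\tr(\iota_\pi\circ(\gamma\wedge-))=0$ for every holomorphic $p$-form $\gamma$ on $F'$.

Choose a Ricci-flat K\"ahler metric on $F'$ \cite{Yau}. By Bochner's principle, every holomorphic tensor field is parallel (see \cite{Bea}). So the $(p,0)$-form $\gamma$ metrically dual to $\pi$ is parallel, hence holomorphic. Up to a nonzero constant, $\gamma\wedge-$ is the pointwise adjoint of $\iota_\pi$. The induced operators on cohomology are then adjoint, up to the same constant, for the inner product given by harmonic representatives. The vanishing of the trace forces $\iota_\pi=0$ on cohomology. Since $\iota_\pi\gamma\in\rH^0(F',\bC)$ is a nonzero multiple of $|\pi|^2$, we conclude that $\pi=0$.
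\end{proof}

\subsection{Bivector fields in general}

\begin{proof}[Proof of Theorem \ref{thmC}(2)]
We use the notation of Proposition \ref{fibration}. As $\rH^0(Y,\Lambda^2\rT_Y)$ has finite dimension, there is a finite set $\Sigma$ of closed points of $S$ such that a global bivector field vanishing along $Y_z$ for all $z\in\Sigma$ is zero. Choose $s$ such that the conclusion of Proposition \ref{flat} holds for $\Phi^z$ and $M|_{Y_z}$, for every $z\in\Sigma$. This excludes only finitely many integers.

The equivalence $\Phi_s$ restricts to $\Phi_s^\circ$, which restricts to $\Phi^z_s$. Lemma \ref{related} applies to both restrictions. Twisting by $M$ acts trivially on $\HH^0$, so we still have $\Phi^\circ_{s*}(f^*\varphi)=g^*\varphi$.

Let $\pi\in\rH^0(Y,\Lambda^2\rT_Y)$, and suppose that $\xi=\Phi_{s*}^{-1}\pi$ has $\xi^{(2)}=0$. The restrictions $\xi^\circ,\pi^\circ$ to $X^\circ,Y^\circ$ satisfy $\Phi^\circ_{s*}\xi^\circ=\pi^\circ$. For $\varphi\in\cO(S)$, put
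\[\eta_\varphi=[\xi^\circ,f^*\varphi],\qquad v_\varphi=[\pi^\circ,g^*\varphi]=\pm\pi^\circ(d(g^*\varphi),-).\]
By Theorem \ref{formality}, $\Phi^\circ_{s*}\eta_\varphi=v_\varphi$. Since $\xi^{(2)}=0$, the class $\eta_\varphi$ lies in $\rH^1(X^\circ,\cO)$. Hence $[\eta_\varphi,f^*\psi]=0$ for all $\psi\in\cO(S)$, and so $v_\varphi(g^*\psi)=0$. In other words, the vector field $v_\varphi$ is tangent to the fibres of $g$.

Fix $z\in\Sigma$. Then $v_\varphi$ is related to a vector field $v$ on $Y_z$, so $\eta_\varphi$ is related to $\zeta=(\Phi^z_{s*})^{-1}v$. As $\eta_\varphi^{(1)}=0$ and $\rT_{X_z}\to\rT_X|_{X_z}$ is injective, we get $\zeta^{(1)}=0$. Proposition \ref{flat} with $p=1$ gives $v=0$.

The forms $d(g^*\varphi)$ span the conormal bundle of $Y_z$. We have therefore shown that $\pi|_{Y_z}$ is a section $\pi_z$ of $\Lambda^2\rT_{Y_z}$. That is, $\pi^\circ$ is related to $\pi_z$. Then $\xi^\circ$ is related to $(\Phi^z_{s*})^{-1}\pi_z$, whose bivector component must vanish because $\xi^{(2)}=0$. Proposition \ref{flat} with $p=2$ gives $\pi_z=0$. This holds for all $z\in\Sigma$, so $\pi=0$.
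\end{proof}

\section{Conjugating the weight gradings}\label{conj}

We return to an arbitrary field $k$ of characteristic $0$.

\subsection{Cocharacters in general position}

\begin{lemma}\label{group}
Let $G$ be a connected linear algebraic group over $k$, let $W$ be a finite-dimensional representation, and let $\lambda,\mu\colon\Gm\to G$ be cocharacters. Suppose that there are $g,h\in G(k)$ with
\[gW_{\lambda\ge i}\cap W_{\mu<i}=0\quad\text{and}\quad hW_{\mu\ge i}\cap W_{\lambda<i}=0\qquad\text{for all }i\in\mathbf Z.\]
Then there is $a\in G(k)$ such that $a\lambda a^{-1}$ commutes with $\mu$ and acts on $W$ in the same way as $\mu$.
\end{lemma}

\begin{proof}
Let $W'\subset W$ be a subrepresentation. The first hypothesis gives $\dim W'_{\lambda\ge i}\le\dim W'_{\mu\ge i}$, and the second gives the reverse inequality. Hence
\begin{equation}\label{opposite}
W'=gW'_{\lambda\ge i}\oplus W'_{\mu<i}\qquad\text{for all }i.
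\end{equation}
The same then holds for every subquotient, since the two subspaces span it and have complementary dimensions. In particular, \eqref{opposite} holds for the sum $\overline W$ of the composition factors of $W$.

Choose a Levi decomposition $G=R\ltimes U$. Every torus of $G$ is $U(k)$-conjugate to a torus of $R$ \cite{Mos}, and the maximal split tori of $R$ are $R(k)$-conjugate \cite[20.9]{Bor}. The lemma is unchanged on replacing $\lambda$ or $\mu$ by a $G(k)$-conjugate. So we may assume that both factor through one maximal split torus $T\subset R$. The unipotent radical $U$ acts trivially on $\overline W$, so in \eqref{opposite} for $\overline W$ we may take $g\in R(k)$.

Choose minimal parabolic $k$-subgroups $P^+,P^-$ of $R$ which contain $T$ and lie in the parabolic subgroups defined by $\lambda$ and $\mu^{-1}$ respectively. Then $P^+$ preserves each $\overline W_{\lambda\ge i}$, and $P^-$ preserves each $\overline W_{\mu<i}$. By the Bruhat decomposition \cite[21.15]{Bor}, we can write $g=p^-ap^+$ with $p^\pm\in P^\pm(k)$ and with $a\in R(k)$ normalising $T$. Putting $\lambda'=a\lambda a^{-1}$, we get
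\[\overline W=\overline W_{\lambda'\ge i}\oplus\overline W_{\mu<i}\qquad\text{for all }i.\]
Both $\lambda'$ and $\mu$ are cocharacters of $T$, so they commute. The last formula says that a weight $\chi$ of $T$ on $\overline W$ has $\langle\chi,\lambda'\rangle\ge i$ if and only if $\langle\chi,\mu\rangle\ge i$. Since $W$ and $\overline W$ have the same weights, $\lambda'$ and $\mu$ agree on $W$.
\end{proof}

\begin{remark}
Both hypotheses are needed. In the group of upper triangular matrices acting on $k^2$, the cocharacters $\lambda(t)=\mathrm{diag}(1,t)$ and $\mu(t)=\mathrm{diag}(t,1)$ satisfy the first but are not conjugate.
\end{remark}

\subsection{Automorphisms of minimal $L_\infty$-algebras}
Let $H$ be a minimal $L_\infty$-algebra of finite total dimension over $k$. Let $(E,d)$ be its completed Chevalley--Eilenberg algebra, with maximal ideal $\fm$. The $L_\infty$-automorphisms of $H$ correspond to the continuous automorphisms of $(E,d)$. For $N\ge2$, let $A_N$ be the linear algebraic group of automorphisms of the augmented dg algebra $(E/\fm^N,d)$. We identify $A_2$ with the group $\mathrm{GL}(H)$ of graded linear automorphisms.

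By an \emph{action} of a split torus on $H$ we mean a compatible system of homomorphisms to the groups $A_N$. Its \emph{linear part} is the homomorphism to $A_2$. A weight grading respected by the brackets defines an action of $\Gm$.

\begin{lemma}\label{linfty}\,
\begin{enumerate}
\item There is a closed subgroup $A\subset\mathrm{GL}(H)$ whose $k$-points are exactly the linear parts of the $L_\infty$-automorphisms of $H$. The linear part of every action of $\Gm$ factors through $A$.
\item Let $\lambda,\mu$ be actions of $\Gm$ on $H$ whose linear parts commute. There is an $L_\infty$-automorphism $u$ with linear part the identity such that $u\lambda u^{-1}$ commutes with $\mu$.
\item Every action of $\Gm^2$ on $H$ comes from a bigrading respected by the brackets, after transporting the $L_\infty$-structure along an isomorphism with linear part the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
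(1) The images of $A_{N'}\to A_N$ for $N'\ge N$ form a decreasing chain of closed subgroups. It stabilises at some $B_N$. Each map $B_{N+1}\to B_N$ is surjective. Its kernel $K_N$ acts trivially on $\fm/\fm^2$, hence on each $\fm^r/\fm^{r+1}$, and so is unipotent. In characteristic $0$ this implies that $B_{N+1}(k)\to B_N(k)$ is surjective. The automorphism group is $\varprojlim B_N(k)$, and it therefore surjects onto each $B_N(k)$. Any action factors through the groups $B_N$, so we may take $A=B_2$.

(2) Suppose that $\lambda$ and $\mu$ commute in $B_N$, so that they generate a split torus there. Its preimage in $B_{N+1}$ is an extension of a split torus by $K_N$. The maximal split tori of this preimage are conjugate under $K_N(k)$. Hence, after conjugating $\lambda$ by an element of $K_N(k)$, the images of $\lambda$ and $\mu$ in $B_{N+1}$ lie in one torus and commute. Lift this element to an automorphism $u_N$ and continue. As $u_N$ is the identity modulo $\fm^N$, the product $\cdots u_3u_2$ converges to the required $u$.

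(3) Representations of $\Gm^2$ are semisimple. So we can inductively choose compatible equivariant sections of the maps $\fm/\fm^N\to\fm/\fm^2$, preserving cohomological degree. Their limit gives free topological generators of $E$ which are homogeneous for $\Gm^2$. In these coordinates $d$ preserves the bigrading.
\end{proof}

\subsection{A common minimal model}

\begin{proof}[Proof of Theorem \ref{thmB}]
Apply homotopy transfer with a contraction which preserves weights. This gives weight-graded minimal models of $\fp_X$ and $\fp_Y$, on the finite-dimensional spaces $\HT^{\bullet+1}(X)$ and $H=\HT^{\bullet+1}(Y)$. By Theorem \ref{formality}, an equivalence $\Phi$ yields an $L_\infty$-isomorphism between them with linear part $\Phi_*$. Let $\mu$ be the action of $\Gm$ on $H$ defined by the weights of $\fp_Y$, and let $\lambda$ be the action transported from $\fp_X$. Denote their linear parts by $\mu_1$ and $\lambda_1$.

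Choose ample line bundles $L$ on $X$ and $M$ on $Y$, and put
\[\tau_L=\Phi_*\circ(L\otimes-)_*\circ\Phi_*^{-1},\qquad\tau_M=(M\otimes-)_*.\]
By Theorem \ref{formality}, these are $k$-points of the group $A$ of Lemma \ref{linfty}. Let $G$ be the identity component of the smallest closed subgroup of $A$ containing $\tau_L$, $\tau_M$ and the images of $\lambda_1$ and $\mu_1$.

Choose $s$ sufficiently large and divisible that $g=\tau_M^s$ and $h=\tau_L^s$ lie in $G(k)$, and that Theorem \ref{thmC} holds for both $(\Phi,M)$ and $(\Phi^{-1},L)$. We check the hypotheses of Lemma \ref{group} for
\[W=H^{\le1}=\HT^0(Y)\oplus\HT^1(Y)\oplus\HT^2(Y).\]
Only the weights $-1,0,1$ occur in $W$, so only $i=1$ and $i=0$ need attention.
\begin{itemize}
\item The space $gW_{\lambda_1\ge1}$ is $\Phi_{s*}\rH^{\le2}(X,\cO_X)$, and $W_{\mu_1<1}$ consists of the classes $\xi$ with $\xi^{(0)}=0$. They meet trivially by Theorem \ref{thmC}(1), the case of degree $0$ being clear.
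\item The space $gW_{\lambda_1\ge0}$ consists of the classes $\Phi_{s*}\xi$ with $\xi\in\HT^{\le2}(X)$ and $\xi^{(2)}=0$, and $W_{\mu_1<0}=\rH^0(Y,\Lambda^2\rT_Y)$. They meet trivially by Theorem \ref{thmC}(2).
\end{itemize}
The conditions on $h$ follow by exchanging $X$ and $Y$.

Let $a\in G(k)$ be given by Lemma \ref{group}. By Lemma \ref{linfty}(1), it lifts to an $L_\infty$-automorphism, and we replace $\lambda$ by its conjugate under this lift. The linear parts of $\lambda$ and $\mu$ now commute, and they agree on $H^{\le1}$. By Lemma \ref{linfty}(2), a further conjugation of $\lambda$ makes the actions themselves commute without changing the linear parts. By Lemma \ref{linfty}(3), we may assume that they come from a bigrading respected by the brackets.

None of these steps changes the equivariant $L_\infty$-isomorphism class of $(H,\lambda)$ or of $(H,\mu)$. This proves (1) and (2). The resulting $L_\infty$-isomorphism between the two original minimal models has linear part
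\begin{equation}\label{gamma}
\gamma=a\circ\Phi_*\colon\HT^\bullet(X)\longrightarrow\HT^\bullet(Y).
\end{equation}
So $\gamma$ preserves Schouten brackets, and it preserves weights on $\HT^{\le2}$.
\end{proof}

\section{Applications}

\subsection{Derived invariance of the deformation functor}
An $L_\infty$-algebra $\mathfrak h$ determines a formal moduli problem $\Def_{\mathfrak h}$ with tangent fibre $\mathfrak h[1]$ \cite[\S2]{DAGX}. For $\mathfrak h=\mathrm R\Gamma(X,\rT_X)$, its restriction to discrete Artinian algebras is the groupoid-valued functor $\Def_X$ \cite{Hin}. We need the following form of the Goldman--Millson criterion \cite[Theorem 2.4]{GM}.

\begin{lemma}\label{GM}
Let $\mathfrak h\to\mathfrak h'$ be a map of $L_\infty$-algebras which is bijective on $\rH^i$ for $i\le1$ and injective on $\rH^2$. Then $\Def_{\mathfrak h}(B)\to\Def_{\mathfrak h'}(B)$ is an equivalence for every discrete Artinian local $k$-algebra $B$ with residue field $k$.
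\end{lemma}

\begin{proof}
We induct on the length of $B$, the case $B=k$ being trivial. Choose a surjection $B\to B'$ whose kernel has length one. Then $B\simeq B'\times_{k\oplus k[1]}k$, so $\Def_{\mathfrak h}(B)$ is the fibre over the basepoint of
\[\Def_{\mathfrak h}(B')\longrightarrow\Def_{\mathfrak h}(k\oplus k[1])=\Omega^\infty(\mathfrak h[2]),\]
and similarly for $\mathfrak h'$. By hypothesis, $\Omega^\infty(\mathfrak h[2])\to\Omega^\infty(\mathfrak h'[2])$ is an inclusion of connected components. The claim for $B$ thus follows from the claim for $B'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $(H,\lambda,\mu)$ be as in Theorem \ref{thmB}. The parts $H_{\lambda=0}$ and $H_{\mu=0}$ of weight $0$ are $L_\infty$-subalgebras. They are minimal models of $\mathrm R\Gamma(X,\rT_X)$ and $\mathrm R\Gamma(Y,\rT_Y)$ respectively. Let $\mathfrak h$ be their intersection. The inclusions
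\[H_{\lambda=0}\longleftarrow\mathfrak h\longrightarrow H_{\mu=0}\]
are injective in every degree, and bijective in degrees at most $1$. All three differentials vanish, so Lemma \ref{GM} applies. It gives natural equivalences
\[\Def_X(B)\xleftarrow{\ \simeq\ }\Def_{\mathfrak h}(B)\xrightarrow{\ \simeq\ }\Def_Y(B).\]

Now let $k=\bC$. By GAGA, the completed local ring of the Kuranishi space of $X$ is a hull of $\pi_0\Def_X$. Hulls are unique up to isomorphism, so the two Kuranishi spaces are formally isomorphic. Formally isomorphic germs of analytic spaces are isomorphic, by Artin's approximation theorem \cite{Art}.
\end{proof}

\subsection{Further invariants}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is immediate from Theorem \ref{thmA}. For (2), the map $\gamma$ of \eqref{gamma} identifies the spaces of bivector fields. It satisfies $[\gamma\pi,\gamma\pi]=\gamma[\pi,\pi]$, so it identifies the subschemes defined by $[\pi,\pi]=0$.

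For (3), let $J_Y\subset\HT^2(Y)$ be the kernel of $\xi\mapsto\iota_\xi$, and define $J_X$ similarly. These subspaces are graded by weight, because the three summands of $\HT^2$ act with different degrees. By Theorem \ref{action}, $\Phi_*J_X=J_Y$, and $J_Y$ is stable under $\tau_L$ and $\tau_M$. So $J_Y$ is stable under the group $G$ in the proof of Theorem \ref{thmB}, and $\gamma J_X=J_Y$. Taking the parts of weight $0$ proves the claim.
\end{proof}

\begin{remark}
Theorem \ref{thmA} concerns discrete Artinian rings. We do not know whether $\Def_X$ and $\Def_Y$ also agree as derived formal moduli problems. This would imply $h^q(\rT_X)=h^q(\rT_Y)$ for all $q$. For varieties with trivial canonical bundle, it would thus give the derived invariance of every Hodge number $h^{1,q}$, which is part of a conjecture attributed to Kontsevich. By Section \ref{conj}, it would be enough to verify the hypotheses of Lemma \ref{group} on all of $\HT^\bullet$.
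\end{remark}

\begin{thebibliography}{DAGX}

\bibitem[Abu]{Abu26} R. Abuaf, \emph{Derived invariance of holomorphic two-forms and homological motives of stably holomorphically symplectic varieties}, arXiv:2611.11708.

\bibitem[AB]{AB} N. Addington and D. Bragg, \emph{Hodge numbers are not derived invariants in positive characteristic}, Math. Ann. 387 (2023).

\bibitem[Art]{Art} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).

\bibitem[Bea]{Bea} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem[BBP]{BBP} O. Ben-Bassat, J. Block and T. Pantev, \emph{Non-commutative tori and Fourier--Mukai duality}, Compos. Math. 143 (2007).

\bibitem[BFN]{BFN} D. Ben-Zvi, J. Francis and D. Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. 23 (2010).

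\bibitem[Bor]{Bor} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem[CRV]{CRV} D. Calaque, C. A. Rossi and M. Van den Bergh, \emph{C\u{a}ld\u{a}raru's conjecture and Tsygan's formality}, Ann. of Math. 176 (2012).

\bibitem[CV]{CV} D. Calaque and M. Van den Bergh, \emph{Hochschild cohomology and Atiyah classes}, Adv. Math. 224 (2010).

\bibitem[Cam]{Cam} F. Campana, \emph{Orbifolds, special varieties and classification theory: an appendix}, Ann. Inst. Fourier 54 (2004), 631--665.

\bibitem[GM]{GM} W. Goldman and J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).

\bibitem[Hin]{Hin} V. Hinich, \emph{Descent of Deligne groupoids}, Int. Math. Res. Not. (1997).

\bibitem[Huy]{Huy} D. Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

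\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. 61 (2002).

\bibitem[Kel]{Kel} B. Keller, \emph{On differential graded categories}, Proc. ICM 2006, vol. II; see also \emph{Derived invariance of higher structures on the Hochschild complex}, preprint, 2003.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kon]{Kon} M. Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).

\bibitem[Kur]{Kur} R. Kurama, \emph{Derived deformation theory of gerbes and twisted derived categories}, arXiv:2611.40478.

\bibitem[LV]{LV} W. Lowen and M. Van den Bergh, \emph{Hochschild cohomology of abelian categories and ringed spaces}, Adv. Math. 198 (2005).

\bibitem[DAGX]{DAGX} J. Lurie, \emph{Derived algebraic geometry X: formal moduli problems}, 2011.

\bibitem[MS]{MS} E. Macr\`i and P. Stellari, \emph{Infinitesimal derived Torelli theorem for K3 surfaces} (with an appendix by S. Mehrotra), Int. Math. Res. Not. (2009).

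\bibitem[Moo]{Moo} S. A. Moore, \emph{The period map from commutative to noncommutative deformations}, arXiv:2512.24347.

\bibitem[Mor]{Mor} H. Morimura, \emph{Algebraic deformations and Fourier--Mukai transforms for Calabi--Yau manifolds}, arXiv:2203.04901.

\bibitem[Mos]{Mos} G. D. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. 78 (1956).

\bibitem[PS]{PS} M. Popa and C. Schnell, \emph{Derived invariance of the number of holomorphic $1$-forms and vector fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[Tae]{Tae} L. Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom. Topol. 27 (2023).

\bibitem[Tod06]{Tod06} Y. Toda, \emph{Fourier--Mukai transforms and canonical divisors}, Compos. Math. 142 (2006).

\bibitem[Tod09]{Tod09} Y. Toda, \emph{Deformations and Fourier--Mukai transforms}, J. Differential Geom. 81 (2009).

\bibitem[To\"e]{Toe} B. To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. 167 (2007).

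\bibitem[Vak]{Vak} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006).

\bibitem[VdB]{VdB} M. Van den Bergh, \emph{On global deformation quantization in the algebraic case}, J. Algebra 315 (2007).

\bibitem[Yau]{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}
\end{document}
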